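\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dlog}{\operatorname{dlog}}
\numberwithin{equation}{subsection}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\begin{document}
\title{Weight functions attain their minimum}
\author{Claude}
\date{Autonomous unpublished manuscript}

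\begin{abstract}
Let $X$ be a smooth and proper variety over a complete discretely valued field $K$ with perfect residue field of characteristic $p>0$, for instance a $p$-adic field. We prove that the weight function of every non-zero pluricanonical form on $X$ attains its infimum at a divisorial point. Thus Kontsevich--Soibelman skeleta are non-empty in every dimension and every residue characteristic. The minimal weight is rational, with denominator bounded in terms of $p$ and the degrees of the defining equations. After a finite extension of $K$, it is invariant under further base change and is attained on a smooth model. The proofs assume neither resolution of singularities nor semi-stable reduction.
\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and perfect residue field $k$, and let $\omega$ be a non-zero pluricanonical form on a smooth and proper $K$-variety $X$. Extending a construction of Kontsevich and Soibelman \cite{KS}, Musta\c{t}\u{a} and Nicaise \cite{MN} assigned a rational number $\wt_\omega(x)$ to each divisorial point $x$ of $X^{\an}$. The {\em Kontsevich--Soibelman skeleton} $\Sk(X,\omega)$ is the closure of the set of divisorial points of minimal weight. The union of these skeleta is the {\em essential skeleton} $\Sk(X)$. It is governed by the minimal model program when $k$ has characteristic zero \cite{NX}, and Baker and Nicaise \cite{BN} determined it for curves in every residue characteristic.

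These results start from an $snc$-model. If $k$ has characteristic $p>0$, such models are known to exist in general only when $\dim X\leq 2$ \cite{Lip,CP}. Without them, it has been open whether the weight function has a minimum at all, and hence whether $\Sk(X,\omega)$ is non-empty; see \cite[(3.4.1)]{Ni} and \cite[\S2.2]{JN}. Temkin's theorem on the maximality locus of the K\"ahler seminorm \cite{Tem} is likewise confined to residue characteristic zero. The purpose of this paper is to settle the existence question, in equal and in mixed characteristic.

\medskip

Section \ref{sec:weights} collects properties of weights. Section \ref{sec:cartier} studies the Cartier operator on a filtered function field, and Section \ref{sec:bounded} uses it to describe certain divisorial points by functions of bounded degree. The main results are in Section \ref{sec:min}. Theorem \ref{thm:main} states that the weight function of a rational pluricanonical form attains its infimum whenever it is bounded below, and gives a bound for the denominator of the minimum that is uniform in $K$. It follows that $\Sk(X,\omega)$ is non-empty, and that $\Sk(X)$ is non-empty exactly when $X$ has non-negative Kodaira dimension (Corollary \ref{cor:nonempty}). Theorem \ref{thm:stable} states that, after a finite extension of $K$, the minimal weight no longer changes and is attained on a smooth model. This is a prediction of the semi-stable reduction conjecture. Finally, the log canonical threshold of the special fiber of a regular projective model is rational and computed by a divisor (Corollary \ref{cor:lct}). We do not prove that $\Sk(X,\omega)$ is a finite polyhedron.

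The proof is an induction on the dimension. We fiber $X$ over the affine line, minimize the weight in each fiber, and study the slopes of the resulting function on the Berkovich line, in the spirit of \cite{BN}. The danger is that this function keeps decreasing along branches defined by polynomials of larger and larger degree. Its slopes have bounded denominators, so a negative slope is bounded away from zero. The Cartier operator converts this gap into a bound on degrees.

Several ingredients have precedents. The Cartier operator divides degrees by $p$, which also underlies the rationality of $F$-thresholds \cite{BMS}. The iteration in Proposition \ref{prop:ladder} is modelled on Siu's proof of the invariance of plurigenera \cite{Siu}, and our notion of cost is related to Frobenius--Seshadri constants \cite{MuSc}. Log discrepancies of general valuations in characteristic $p$ are studied in \cite{Tem,Can}. The argument that carries us to mixed characteristic is that of the restriction theorem of Ma and Schwede \cite[\S5]{MaSc}, and rests on Andr\'e's big Cohen--Macaulay algebras \cite{An}.

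\subsection{Notation}
\sss For the sake of the induction we allow imperfect residue fields: from now on, $k$ is finitely generated over a perfect field $k_0$ of characteristic $p>0$. We write $\pi$ for a uniformizer in $R$ and $v$ for the valuation with $v(\pi)=1$. Varieties are integral and smooth. The letter $q=p^e$ always denotes a power of $p$. A product $AB$ of two subsets of a ring or module means the additive group generated by the products $ab$.

\sss For $g=(g_1,\ldots,g_n)$ we write $dg=dg_1\wedge\cdots\wedge dg_n$ and $\dlog g=dg/(g_1\cdots g_n)$. If the $g_i$ are algebraically independent over $K$, then $\eta_w$ denotes the Gauss valuation on $K(g)$ that gives $g_i$ the value $w_i$.

\section{Weights and reductions}\label{sec:weights}
\subsection{The weight function}
\sss Let $X$ be a $K$-variety of dimension $n$ with function field $E$. A {\em divisorial point} $x$ is a real valuation $v_x$ on $E$ that extends $v$ and whose residue field has transcendence degree $n$ over $k$. Its valuation ring $(\cO_x,\fm_x)$ is discrete and essentially of finite type over $R$. Let $\theta_x$ generate the lattice $\Lambda_x=\pi\fm_x^{-1}\omega_{\cO_x/R}$ in $\Omega^n_{E/K}$. For a non-zero rational $m$-canonical form $\omega$ we set
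$$\wt_\omega(x)=\tfrac1m v_x(\omega/\theta_x^m),\qquad \wt_{\min}(\omega)=\inf_x\wt_\omega(x).$$
This is the normalization of \cite{JN}; the function in \cite{MN,BN} is $m(\wt_\omega+1)$. We use three standard properties.
\begin{enumerate}
\item[(W1)] A non-zero form $\dlog g$ has non-negative weight everywhere. On $K(g)$ it has weight zero at $\eta_w$ for all $w\in\Q^n$.
\item[(W2)] Let $X\to Y$ be smooth and let $y$ be a divisorial point of $Y$, with completed residue field $\mathscr{H}(y)$. The divisorial points $x$ over $y$ are the divisorial points of the components of $X\times_Y\mathscr{H}(y)$. For a relative canonical form $\theta$ and a canonical form $\theta'$ on $Y$, we have $\wt_{\theta\wedge\theta'}(x)=\wt_\theta(x)+\wt_{\theta'}(y)$, where $\wt_\theta$ is computed over $(\mathscr{H}(y),v_y)$.
\item[(W3)] For a finite separable extension of function fields and a canonical form $\theta$, we have $\wt_{\Tr\,\theta}(y)\geq\min_{x\mapsto y}\wt_\theta(x)$.
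\end{enumerate}
The first holds because $\Lambda_x$ is the determinant of the module of logarithmic differentials (compare \cite[\S3.3]{EHN}) and Gauss points come from toric models. The second is the transitivity of canonical modules. For the third, recall that in an extension of complete discrete valuation rings with different $\mathfrak{D}$ and ramification index $e_0$, one has $\Tr(\fm_x^i\mathfrak{D}^{-1})=\fm_y^{\lfloor i/e_0\rfloor}$.

\subsection{Reduction at a divisorial point}
\sss\label{sss:red} Choose $\ell>0$ with $v_x(E^\times)\subset\frac1\ell\Z$. Let $K'$ be the completion of $K(\varsigma)$ for the Gauss valuation with $v(\varsigma)=-1/\ell$. Write $R'$ for its valuation ring and $x'$ for the Gauss extension of $x$ to $X_{K'}$. The extension $K'/K$ is regular. By (W1) and (W2), the weight at a divisorial point of $X_{K'}$ is at least the weight at its image in $X^{\an}$, with equality at $x'$.

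Let $F_0\subset F$ be the residue fields of $K'$ and $x'$. The {\em reduction} $\tilde h\in F$ of $h\in E^\times$ is the residue of $h\varsigma^{\ell v_x(h)}$. The reductions are the non-zero homogeneous elements of the graded ring $\mathrm{gr}_xE$ of the valuation. This ring has fraction field $F$, and $F_0=k(\tilde\pi)$. Functions $g_i$ have algebraically independent reductions over $F_0$ if and only if $v_x$ is a Gauss valuation on $K(g)$.

The element $\varsigma^{-1}$ is a uniformizer in both $R'$ and $\cO_{x'}$. Hence $\Lambda_{x'}=\omega_{\cO_{x'}/R'}$, with fiber $\omega_{F/F_0}$. We identify this fiber with
$$\omega_F=\Omega^d_{F/k_0},\qquad d=\mathrm{trdeg}(F/k_0),$$
by choosing a generator of $\omega_{F_0}$. After scaling by a power of $\varsigma$, each $m$-canonical form $\omega$ on $X$ has a reduction $\tilde\omega\in\omega_F^{\otimes m}$, defined up to $F_0^\times$. Transitivity of canonical modules has two consequences. Applied to $\cO_{x'}/\cO_x/R$, it shows that $\tilde\omega$ is, up to $F_0^\times$, homogeneous for the grading of $\mathrm{gr}_xE$. Applied in the situation of (W2), it shows that passing to the fiber changes $\tilde\omega$ only by a scalar from the enlarged field $F_0$.

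\sss A {\em logarithmic form} is a non-zero element of $\omega_F$ of the shape $\dlog t$. Divisorial valuations on $F$ are taken over $k_0$, with values in $\Q$. For such a valuation $\nu$ and $0\neq s\in\omega_F^{\otimes r}$, put
$$A_s(\nu)=\tfrac1r\max_\eta\nu(s/\eta^r),$$
where $\eta$ runs through the logarithmic forms. This is the usual log discrepancy: if $\nu$ is the order along a prime divisor, it equals $1+\mathrm{ord}(s)/r$. It controls the slopes of the weight function.

\begin{lemma}\label{lem:slope}
Let $\nu$ be a divisorial valuation on $F$ that is trivial on $F_0$. For all small rational $\varepsilon>0$ there is a divisorial point $x_\varepsilon$ with
$$\wt_\omega(x_\varepsilon)\leq\wt_\omega(x)+\varepsilon A_{\tilde\omega}(\nu).$$
Suppose that $x$ restricts to $\eta_\alpha$ on $K(P)$ for some $P\in E$, and that either $\nu(\tilde P)\neq0$ or $\nu$ is trivial on $F_0(\tilde P)$. Then we can choose $x_\varepsilon$ over $\eta_{\alpha+\varepsilon\nu(\tilde P)}$.
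\end{lemma}
\begin{proof}
We may assume that $\nu(F^\times)=\Z$. The composite of $v_{x'}$ and $\nu$ dominates a two-dimensional local ring $B$, essentially of finite type over $R'$, that has a prime with localization $\cO_{x'}$ and quotient $\cO_\nu$. By embedded resolution in dimension two \cite{Lip}, we can take $B$ regular with parameters $a,b$, this prime being $(a)$. We can also assume that $\varsigma$, $P$ and the coefficient of $\omega$ in a basis of $\omega_{B/R'}^{\otimes m}$ are monomials in $a,b$ up to units.

Let $x'_\varepsilon$ be the monomial valuation that extends $v$ and gives $b$ the value $\varepsilon$. On such a monomial $h$ it takes the value $v_{x'}(h)+\varepsilon\nu(\tilde h)$. A generator of $(\varsigma ab)^{-1}\omega_{B/R'}$ has weight zero at $x'_\varepsilon$, and its reduction has a simple pole along $\nu$. So $\wt_\omega(x'_\varepsilon)=\wt_\omega(x)+\varepsilon A_{\tilde\omega}(\nu)$, and we take for $x_\varepsilon$ the image of $x'_\varepsilon$.

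If $\nu(\tilde P)\neq0$, then the value of $P$ is irrational for irrational $\varepsilon$. The restriction to $K(P)$ is therefore a Gauss valuation for these $\varepsilon$, and for all $\varepsilon$ by continuity. In the other case, $P\varsigma^{\ell\alpha}$ is a unit in $B$ whose residue is transcendental over $F_0$.
\end{proof}

\section{The Cartier operator on a filtered function field}\label{sec:cartier}
\subsection{Bounded forms}
\sss In this section, $F$ is any finitely generated extension of $k_0$, of transcendence degree $d$, and $F'$ is an intermediate field. A non-zero form $s\in\omega_F^{\otimes r}$ is {\em bounded over $F'$} if $A_s(\nu)\geq0$ for all divisorial $\nu$ that are trivial on $F'$. We show that such a form is almost integral over finitely many logarithmic forms. This statement will take the place of a log resolution.

\begin{lemma}\label{lem:density}
If $s$ is bounded over $F'$, then $\sup_\eta\nu(s/\eta^r)\geq0$ for every real valuation $\nu$ on $F$ that is trivial on $F'$.
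\end{lemma}
\begin{proof}
Suppose that the supremum is $-\gamma<0$. Fix a small rational $\varepsilon>0$ and choose $\eta=\dlog t$ with $\nu(s/\eta^r)>-\gamma-r\varepsilon$. Then $\nu(\eta'/\eta)\geq-\varepsilon$ for every logarithmic form $\eta'$. Replacing one $t_i$ by an arbitrary function, we see that the derivation $t_i\partial/\partial t_i$ lowers $\nu$ by at most $\varepsilon$.

The projections in $F=\bigoplus t^JF^p$ are polynomials of degree $d(p-1)$ in these derivations. By iteration, the projections in $F=\bigoplus t^JF^q$ lower $\nu$ by at most $d(q-1)\varepsilon$. Consider the Taylor homomorphism
$$\tau:F\to F[[Y_1,\ldots,Y_d]],\qquad\tau(t_i)=t_i(1+Y_i).$$
If all entries of $I$ are less than $q$, the coefficient of $Y^I$ in $\tau$ acts on $t^JF^q$ by the scalar $\binom JI$. Thus it lowers $\nu$ by at most $dp|I|\varepsilon$. Give each $Y_i$ the value $\rho=2dp\varepsilon$. Then for $h\neq0$ the series $\tau(h)$ converges, and its constant term $h$ strictly dominates the other terms.

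Let $Z\subset F^\times$ be a finite set that contains the $t_i$, the element $s/\eta^r$, and generators of $F$ and of $F'$ over $k_0$. We claim that, for $z\in Z$, these two properties of $\tau(z)$ persist for all valuations $\nu_0$ near $\nu$ in the topology of pointwise convergence. Let $\chi(t,z)=0$ be a separable polynomial equation over $k_0$, and let $z^*\in F[Y]$ be a high truncation of $\tau(z)$. For $\nu$, the polynomials $z^*$ and $(\partial\chi/\partial z)(\tau(t),z^*)$ have strictly dominant constant terms. The polynomial $\chi(\tau(t),z^*)$ has no constant term, and its value is as large as we wish. These are finitely many strict inequalities, so they also hold for $\nu_0$. Newton's method now gives a convergent root close to $z^*$ with constant term $z$. It equals $\tau(z)$ by uniqueness of the formal root, which proves the claim.

Divisorial valuations are dense among the non-trivial real valuations of $F/F'$. So we can take $\nu_0$ divisorial and trivial on $F'$, with $\nu_0(s/\eta^r)<-\gamma/2$. Compose $\tau$ with the resulting Gauss valuation on convergent series. This defines a valuation $\nu_1$ on $k_0[Z]$, hence on $F$. Since constant terms dominate, $\nu_1$ agrees with $\nu_0$ on $Z$ and is trivial on $F'$. It is divisorial, being a non-trivial restriction of a divisorial valuation on a finite extension of $F(Y)$.

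Under $\tau$, the derivation $t_i\partial/\partial t_i$ becomes $(1+Y_i)\partial/\partial Y_i$, so it lowers $\nu_1$ by at most $\rho$. Hence $\nu_1(\eta'/\eta)\geq-d\rho$ for all $\eta'$, and $rA_s(\nu_1)<-\gamma/2+rd\rho$. For small $\varepsilon$ this contradicts boundedness.
\end{proof}

\begin{prop}\label{prop:integral}
Let $s\in\omega_F^{\otimes r}$ be bounded over $F'$. There is a finite set $\mathfrak a\subset F^\times$ containing $1$ with the following property. For every $N>0$ there is a finite set $\mathcal E$ of logarithmic forms such that each valuation $\nu$ of $F/F'$, of any rank, satisfies $N\nu(s/\eta^r)\geq\nu(a)$ for some $\eta\in\mathcal E$ and $a\in\mathfrak a$.
\end{prop}
\begin{proof}
Choose $\mathfrak a$ such that $B=F'[\mathfrak a]$ is regular with fraction field $F$ and $s$ is regular on $B$. The Zariski--Riemann space of $F/F'$ is quasi-compact and the required inequality is an open condition. So it suffices to treat a single non-trivial $\nu$. Let $\Delta$ be the convex subgroup generated by $\gamma=-\min\nu(\mathfrak a)$.

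If $\Delta$ is the whole value group, then $\nu$ has a real coarsening in which $\gamma>0$, and we apply Lemma \ref{lem:density} to it. Otherwise, the coarsening of $\nu$ by $\Delta$ is centered at a non-zero prime $\fp$ of $B$. Choose $t_1,\ldots,t_d\in B_\fp$ with $t_1\in\fp B_\fp$ whose differentials form a basis of $\Omega_{B_\fp/k_0}$. Then $s/(\dlog t)^r$ lies in $\fp B_\fp$ and has positive value.
\end{proof}

\subsection{The cost of a subfield}
\sss We write $C$ for the Cartier operator on $\omega_F$. It is additive and surjective, and $C(h^p\theta)=hC(\theta)$. It fixes $\dlog t$, and kills $t^I\dlog t$ unless $p$ divides $I$.

\begin{lemma}\label{lem:minimal}
Let $A$ be a $k_0$-subalgebra of $F$ with fraction field $F$. Every non-zero $A$-submodule of $\omega_F$ that is stable under $C$ contains all the forms $b_0\,db_1\wedge\cdots\wedge db_d$ with $b_i\in A$.
\end{lemma}
\begin{proof}
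We may assume that $db=db_1\wedge\cdots\wedge db_d$ is non-zero, so that $F$ is finite over $k_0(b_1,\ldots,b_d)$. Then the submodule contains $g\,db$ for some non-zero $g\in k_0[b_1,\ldots,b_d]$. If $b^I$ occurs in $g$ and $q>\deg g$, then $C^e((b_1\cdots b_d)^{q-1}b^{-I}g\,db)$ is a non-zero scalar multiple of $db$.
\end{proof}

\sss\label{sss:T} Let $F_0$ be an intermediate field of $F/k_0$. Let $F_0\subset V_0\subset V_1\subset\cdots$ be $F_0$-subspaces of $F$ such that $V_iV_j\subset V_{i+j}$ and the ring $V=\bigcup V_j$ has fraction field $F$. We define $\cT_j\subset\omega_F$ as the group generated by the forms
$$C^e(b_0\,db_1\wedge\cdots\wedge db_d),\qquad e\geq0,\quad b_i\in V_{j_i},\quad j_0+\cdots+j_d<p^ej,$$
and we put $\cT=\bigcup\cT_j$. Then $\cT\neq0$, $V_i\cT_j\subset\cT_{i+j}$ and $C^e(\cT_{qj})\subset\cT_j$. By Lemma \ref{lem:minimal},
\begin{equation}\label{eq:regular}
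\cT=\sum_{e\geq0}C^e(a\cT)\qquad\text{for every non-zero }a\in V.
\end{equation}

\begin{lemma}\label{lem:span}
If $g_1,\ldots,g_n\in V_j$ and $F$ is finite over $F'=F_0(g)$, then $\omega_F=F'\cT_{nj+1}$.
\end{lemma}
\begin{proof}
We have $\omega_F=F'\cT_i$ for some $i$, and $F'\subset F'^qV_{njq}$. Take $q\geq i$ and apply $C^e$.
\end{proof}

\sss In the rest of this section we assume that there are a form $\theta\in\omega_F$ and an integer $c\geq0$ such that
\begin{equation}\label{eq:L}
\cT_j\subset V_{j+c}\,\theta\qquad\text{for all }j.
\end{equation}
Let $F_0\subset F'\subset F$ and let $\kappa\geq0$ be an integer. We say that $F'$ has {\em cost at most $\kappa$} if there is a non-zero $a\in V$ with the following property: for every small $\varepsilon>0$ there is a non-zero $a_\varepsilon\in V$ such that
$$a_\varepsilon\,a^{\lceil\varepsilon q\rceil}F'\subset F'^q\,V_{\kappa q}\qquad\text{for all large }q.$$
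Thus $F_0$ has cost $0$. We impose no bound on the degrees of $a$ and $a_\varepsilon$. They disappear from the following estimate.

\begin{lemma}\label{lem:effective}
If $F'$ has cost at most $\kappa$ and $F/F'$ is finite, then $F$ is algebraic over $F_0(V_{(\kappa+1)p+c})$.
\end{lemma}
\begin{proof}
We have $F=F'V_i$ for some $i$, so that $F=a_\varepsilon a^{\lceil\varepsilon q\rceil}F=F^qV_{\kappa q+i}$ for large $q$. Multiplying by a non-zero element of $\cT$, we find $\omega_F=F^q\cT_{(\kappa+1)q}$ for large $q$. Applying $C^{e-1}$ and \eqref{eq:L} gives $F=F^pV_{(\kappa+1)p+c}$. So no non-zero derivation of $F$ vanishes on $V_{(\kappa+1)p+c}$.
\end{proof}

The next lemma says that multiplication by a logarithmic form raises the degree by a bounded amount, as soon as the product lies in $F'\cT$. The bound does not depend on the logarithmic form.

\begin{lemma}\label{lem:step}
Let $F'$ have cost at most $\kappa$, with $a$ as in the definition. Let $b\in F'V_j\cap aF'V$, and let $\eta$ be a logarithmic form with $b\eta\in F'\cT$. Then $b\eta/\theta\in F'V_{j+\kappa+c+1}$.
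\end{lemma}
\begin{proof}
Write $b=ab_1$ with $b_1\in F'V_i$, and fix a small $\varepsilon$ with $\varepsilon i<1$. By \eqref{eq:regular}, $b\eta$ is a finite sum of terms $C^{e_0}(a_\varepsilon\zeta)$ with $\zeta\in F'\cT$. For every $e_1$ we have
$$b\eta=C^{e_1}(b^{p^{e_1}-1}\cdot b\eta).$$
So $b\eta$ is the sum of the corresponding terms $C^e(a_\varepsilon b^{q-p^{e_0}}\zeta)$, where $e=e_0+e_1$. Put $t=\lceil\varepsilon q\rceil$. For large $e_1$, writing $t$ of the factors $b$ as $ab_1$, we get
$$a_\varepsilon b^{q-p^{e_0}}\zeta\in a_\varepsilon a^tF'V_{it+jq}\,\zeta\subset a_\varepsilon a^tF'\cT_{(j+1)q}\subset F'^q\cT_{(j+\kappa+1)q}.$$
Hence $b\eta\in F'\cT_{j+\kappa+1}$, and we conclude by \eqref{eq:L}.
\end{proof}

\begin{prop}\label{prop:ladder}
Let $F'$ have cost at most $\kappa$, and let $0\neq P\in V$.
\begin{enumerate}
\item If $P\in V_j$, then $F'(P)$ has cost at most $\kappa+j$.
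\item Let $s=f\theta^m$ with $f,f^{-1}\in V_1$, and let $\gamma>0$ be rational. Suppose that $A_s(\nu)+\gamma\nu(P)\geq0$ for all divisorial $\nu$ that are trivial on $F'$. Then $F'(P)$ has cost at most $\kappa+\lceil(\kappa+c+2)/\gamma\rceil+2$.
\end{enumerate}
\end{prop}
\begin{proof}
We have
\begin{equation}\label{eq:basis}
F'(P)=\sum_{0\leq i<q}F'(P)^q\,F'\,P^i,
\end{equation}
which gives (1).

For (2), choose a multiple $r$ of $m$ with $r\gamma\in\Z$, and put $u=f^{r/m}P^{r\gamma}\in V$. Then $u\theta^r$ is bounded over $F'$. Take $\mathfrak a$ as in Proposition \ref{prop:integral}, and choose $a_1\neq0$ and $j_1$ with $a_1\mathfrak a\subset V_{j_1}$. Fix $\varepsilon>0$ with $\varepsilon j_1<1/2$ and an integer $N$ with $Nr\gamma\geq1/\varepsilon$. Let $\mathcal E$ be the corresponding set of logarithmic forms, and let $Q$ be the $F'$-span of the elements $\eta/\theta$ with $\eta\in\mathcal E$.

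Put $y=a_1u^N$ and $G=Q^{rN}a_1\mathfrak a$. Every valuation of $F/F'$ satisfies $\nu(y)\geq\min\nu(G)$, so $G/y$ generates the unit ideal in $F'[G/y]$. This gives a relation $y^{i_0}\in\sum_{i=1}^{i_0}y^{i_0-i}G^i$. The finite-dimensional space $M=(F'y+G)^{i_0-1}$ therefore satisfies
$$yM\subset Q^{rN}V_{j_1}M.$$
Multiplying $M$ by a non-zero element of $V$, we can assume that
$$Q^iM\subset aF'V\quad\text{and}\quad Q^iM\theta\subset F'\cT\qquad\text{for }0\leq i\leq rN.$$
The same inclusions hold for all the spaces $y^lM$, because $y\in V$. Put $\kappa_1=\kappa+c+1$. If $y^lM\subset F'V_j$, then $rN$ applications of Lemma \ref{lem:step} show that $y^{l+1}M\subset F'V_{j+rN\kappa_1+j_1}$. Fix $0\neq b\in M$. By induction,
$$b\,(a_1u^N)^l\in F'V_{l(rN\kappa_1+j_1)+O(1)},$$
where $O(1)$ is independent of $l$.

Now let $0\leq i<q$ and $t=\lceil\varepsilon q\rceil$. Write $i=lNr\gamma+i'$ with $0\leq i'<Nr\gamma$. Then $l\leq t$ and $lNr\leq q/\gamma$, and
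$$b\,a_1^tP^i=b\,(a_1u^N)^l\cdot a_1^{t-l}\cdot f^{-lNr/m}\cdot P^{i'}.$$
This element lies in $F'V_j$ for some $j\leq(\kappa_1+1)q/\gamma+tj_1+O(1)$. So for large $q$ it lies in $F'V_{\kappa_2q}$, where $\kappa_2=\lceil(\kappa_1+1)/\gamma\rceil+1$. Using \eqref{eq:basis} and the cost of $F'$, we obtain
$$a_\varepsilon b\,(aa_1)^tF'(P)\subset F'(P)^q\,V_{(\kappa+\kappa_2)q}.$$
The element $aa_1$ does not depend on $\varepsilon$. Clearing the denominator of $b$ raises the bound by at most one.
\end{proof}

\section{Functions of bounded degree at a divisorial point}\label{sec:bounded}
\subsection{Lifting forms from the residue field}
\sss A {\em pair of size $D$} consists of a closed subvariety $U$ of an affine space over $K$ and a form $\omega=f\,(dT)^{m}$, subject to the following conditions:
\begin{itemize}
\item the first $n=\dim U$ coordinates $T=(T_1,\ldots,T_n)$ define an \'etale map on $U$;
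\item $f$ and $f^{-1}$ are among the remaining coordinates;
\item $m$, the degree of $U$ and the dimension of the ambient space are at most $D$.
\end{itemize}
Every non-zero rational pluricanonical form on a variety restricts to such a pair on a dense open subset. We call a quantity {\em bounded} if it is bounded in terms of $p$, $D$ and any other parameters that we specify. Such bounds do not depend on $K$.

\sss Assume that $n\geq1$. Let $\overline U$ be the normalization of the projective closure of $U$, let $H$ be the pullback of the hyperplane at infinity, and put $L_j=H^0(\overline U,jH)\subset\cO(U)$. By B\'ezout's theorem, any $n+1$ elements of $L_j$ satisfy a non-trivial polynomial relation of degree at most $j^nD$. We also have
\begin{equation}\label{eq:forms}
H^0(\overline U,\omega_{\overline U}(jH))\subset L_{j+c}\,dT,\qquad c=D^2.
\end{equation}
Indeed, the divisor $\mathrm{div}(dT)+(n+1)H$ is effective and supported on $H$. A finite birational projection onto a hypersurface shows that its degree is at most $D(D-1)$. Thus $\mathrm{div}(dT)\leq cH$.

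\sss\label{sss:Sigma} Let $x$ be a divisorial point. Let $\Sigma$ be either $\{x\}$, or the finite set of all points over $\eta_w$, where $g\in\cO(U)^n$ has algebraically independent reductions at $x$ and $w=v_x(g)$. Choose $K'$ as in \eqref{sss:red} for all points of $\Sigma$ at once. We define $V_j\subset F$ as the set of residues at $x'$ of those elements of $L_j\otimes K'$ that have non-negative value at $\xi'$ for all $\xi\in\Sigma$.

If $\Sigma=\{x\}$, then $V_j$ is the $F_0$-span of the reductions of elements of $L_j$. In both cases $V$ has fraction field $F$. In the second case this follows from weak approximation, because denominators can be taken in $K'[g]$, where all the $\xi'$ agree. Thus \eqref{sss:T} defines spaces $\cT_j$.

\begin{prop}\label{prop:lift}
Every element of $\cT_j$ is the residue at $x'$ of a form in $H^0(\overline U,\omega_{\overline U}(jH))\otimes K'$ that has non-negative weight at $x'$ and positive weight at $\xi'$ for all $\xi\neq x$ in $\Sigma$. In particular, for $\Sigma=\{x\}$, condition \eqref{eq:L} holds with $\theta=\widetilde{dT}$.
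\end{prop}
\begin{proof}
It suffices to treat a generator $\zeta=C^e(b_0\,db_1\wedge\cdots\wedge db_d)$, with $b_i\in V_{j_i}$ and $\sum j_i<qj$. Put $\varpi=\varsigma^{-1}$ and consider the normal domain $S=\bigoplus(L_i\otimes K')\sigma^i$. Extend each $\xi'$ to a Gauss valuation $\hat\xi$ on $S$ that gives $\sigma$ the value zero.

Choose a normal, finitely generated graded $R'$-algebra $\cR\subset S$ with $\cR[1/\varpi]=S$, on which all the $\hat\xi$ are non-negative. We can assume that $\cR$ contains $\sigma$, lifts of the elements $b_i\sigma^{j_i}$, and $n+1$ elements whose residues are algebraically independent at each $\hat\xi$. Then the centers of the $\hat\xi$ are distinct minimal primes of $\varpi\cR$, with local rings $\cO_{\hat\xi}$. Let $\fp$ be the center of $\hat x$ and put $A=\cR/\fp$. This ring has dimension $n+1$ and fraction field $F(\sigma)$. Let $\fm$ be the graded maximal ideal of $\cR$.

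The $\fm$-adic completion $\widehat\cR$ is a domain, because $\cR$ is a graded domain whose homogeneous parts are finite over $R'$. It has a big Cohen--Macaulay algebra $B$, by \cite{HH} in characteristic $p$ and by \cite{An} in mixed characteristic. This implies that $H^i_\fm(B)=0$ for $i\leq n+1$ and $H^{n+2}_\fm(B)\neq0$. By local duality, $B$ maps onto a non-zero submodule $I$ of $\omega_{\widehat\cR}$. The finite module $I/\fp I$ has dimension $n+1$. Since top local cohomology is right exact,
$$H^{n+1}_\fm(A)\otimes B=H^{n+1}_\fm(B/\fp B)\neq0.$$
Hence the kernel $Z$ of $H^{n+1}_\fm(A)\to H^{n+1}_\fm(B/\fp B)$ is a proper submodule. It is stable under Frobenius, because $B/\fp B$ is an algebra of characteristic $p$.

Let $Z_0$ be the kernel of the connecting map $H^{n+1}_\fm(\cR/\varpi)\to H^{n+2}_\fm(\cR)$. The corresponding map for $B$ is injective, so the image of $Z_0$ in $H^{n+1}_\fm(A)$ lies in $Z$. This image and its Frobenius iterates therefore generate a proper graded submodule that is stable under Frobenius. By graded local duality, its annihilator is a non-zero submodule $\mathcal N$ of $\omega_A\subset\omega_{F(\sigma)}$ that is stable under $C$. The annihilator of $Z_0$ is the image of $\omega_\cR\to\omega_{\cR/\varpi}$. So the inclusion $\omega_A\subset\omega_{\cR/\varpi}$ maps $\mathcal N$ into this image.

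By Lemma \ref{lem:minimal}, $\mathcal N$ contains
$$\sigma^{qj-1-\sum j_i}\,b_0\sigma^{j_0}\,d(b_1\sigma^{j_1})\wedge\cdots\wedge d(b_d\sigma^{j_d})\wedge d\sigma.$$
Applying $C^e$, we see that it contains $\sigma^j\zeta\wedge\dlog\sigma$. Lift this element to the degree $j$ part of $\omega_\cR$. The lift has the shape $\sigma^j\theta\wedge\dlog\sigma$ with $\theta\in H^0(\overline U,\omega_{\overline U}(jH))\otimes K'$. Localizing at $\fp$ shows that $\theta$ has residue $\zeta$ at $x'$. At the other minimal primes of $\varpi\cR$, the module $\omega_A$ vanishes, so the lift is divisible by $\varpi$ there. The last assertion follows from \eqref{eq:forms}.
\end{proof}

\subsection{Test pairs and adapted points}
\sss A {\em test pair of degree $j$} is a pair $(g,h)\in L_j^n\times L_j$ such that $dg\neq0$ and the trace of $h\,dT$ to $K(g)$ is non-zero. For $w\in\Q^n$ we put
$$\mu_{g,h}(w)=\wt_{\Tr(h\,dT)}(\eta_w)-\frac1m\min_{\xi\mapsto\eta_w}v_\xi(h^m/f).$$

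\begin{lemma}\label{lem:test}
Let $(g,h)$ be a test pair of degree $j$.
\begin{enumerate}
\item For each $w\in\Q^n$, some point $\xi$ over $\eta_w$ satisfies $\wt_\omega(\xi)\leq\mu_{g,h}(w)$.
\item There is an integer $N_1>0$, bounded in terms of $j$, with the following property. Cut $\mathbb R^n$ into polytopes by the hyperplanes $a\cdot w=b$, where $b\in\Z$ and $a\in\Z^n$, $0<|a|\leq N_1$. On each closed polytope, $\mu_{g,h}$ is affine, with bounded linear part and with coefficients in $\frac1{N_1}\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\wt_\omega(\xi)=\wt_{h\,dT}(\xi)-v_\xi(h^m/f)/m$, so (1) follows from (W3).

By \eqref{eq:forms}, the functions $h\,dT/\dlog g$ and $h^m/f$ are quotients of elements of $L_{j'}$ with $j'$ bounded. So the coefficients of their characteristic polynomials over $K(g)$ are rational functions of bounded degree. By (W1), the first term of $\mu_{g,h}$ is the value at $\eta_w$ of one of these coefficients. The minimum in the second term is $\min_iv_{\eta_w}(c_i)/i$, where $c_i$ is the $i$-th coefficient for $h^m/f$. Finally, the value of a polynomial at $\eta_w$ is a minimum of functions $a\cdot w+b$, where $a$ is one of its exponents and $b\in\Z$.
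\end{proof}

The polytopes in (2) have bounded diameter, and their vertices have bounded denominators.

\begin{prop}\label{prop:chart}
Let $g\in L_j^n$ have algebraically independent reductions at $x$, with $dg\neq0$, and put $w=v_x(g)$. There is an integer $j'$, bounded in terms of $j$, such that:
\begin{enumerate}
\item the reductions of the elements of $L_{j'}$ span $F$ over $F_0(\tilde g)$;
\item there is a test pair $(g,h)$ of degree $j'$ with $\mu_{g,h}(w)\leq\wt_\omega(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $F'=F_0(\tilde g)$. Part (1) follows from Lemma \ref{lem:span} and \eqref{eq:L}, with $\Sigma=\{x\}$.

For (2), let $\Sigma$ be the fiber over $\eta_w$. We first work over $K'$. By duality for the integral closure of $\cO_{\eta'_w}$, the trace reduces to a non-zero $F'$-linear map $\mathrm{tr}:\omega_F\to\omega_{F'}$. This map computes the residue of the trace of any form that has non-negative weight at $x'$ and positive weight at the other $\xi'$. By Lemma \ref{lem:span}, there is $\zeta\in\cT_{nj+1}$ with $\mathrm{tr}(\zeta)\neq0$. Let $\theta$ be a lift as in Proposition \ref{prop:lift}, and put
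$$b=(\theta/dT)^m/f,\qquad h=\frac{\theta}{(1+\lambda b)\,dT},$$
where $\lambda\in K'$ satisfies $v_{x'}(\lambda b)=0$. Note that $v_{x'}(b)=-m\,\wt_\omega(x)$.

We can rescale $\lambda$ by a unit with any residue $z\in F_0^\times$, and $F_0$ is infinite. For all but finitely many $z$ we have $v_{\xi'}(1+\lambda b)=\min\{0,v_{\xi'}(\lambda b)\}$ for every $\xi\in\Sigma$. This gives $v_{\xi'}(h^m/f)\geq v_{x'}(b)$. The residue of $\Tr(h\,dT)$ is then a rational function of $z$ with value $\mathrm{tr}(\zeta)$ at $z=0$. So for general $z$, the form $\Tr(h\,dT)$ has weight zero, and $\mu_{g,h}(w)\leq\wt_\omega(x)$.

It remains to descend to $K$. Multiplying $h$ by an element of $K'(g)^\times$ does not change $\mu_{g,h}$. The denominator of $h$ satisfies an equation of bounded degree over $K'[g]$, so we may assume that $h\in L_{j'}\otimes K'$ with $j'$ bounded. After approximating its coefficients and clearing denominators, we have $h=\sum h_i\varsigma^i$ with $h_i\in L_{j'}$. Choose $i$ such that the term $\Tr(h_i\,dT)\varsigma^i$ has the same weight as $\Tr(h\,dT)$. Since $v_{\xi'}(h_i\varsigma^i)\geq v_{\xi'}(h)$ for all $\xi$, we get $\mu_{g,h_i}(w)\leq\mu_{g,h}(w)$.
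\end{proof}

\sss We say that $x$ is {\em $N$-adapted} if there are polynomials $P_i\in K[T_1,\ldots,T_i]$, for $1\leq i\leq n$, whose reductions are algebraically independent over $F_0$ and satisfy the following conditions.
\begin{itemize}
\item[$(*)_i$] Either $P_i=T_i$, or there is a rational $\gamma\geq1/N$ such that
$$A_{\tilde\omega}(\nu)+\gamma\,\nu(\tilde P_i)\geq0$$
for all divisorial valuations $\nu$ on $F$ that are trivial on $F_0(\tilde P_1,\ldots,\tilde P_{i-1})$.
\end{itemize}
There is no restriction on the degrees of the $P_i$.

\begin{prop}\label{prop:adapted}
If $x$ is $N$-adapted, then there is $g\in L_j^n$ as in Proposition \ref{prop:chart}, with $j$ bounded in terms of $N$. If we only assume $(*)_i$ for $i\geq2$, and $P_1$ is separable, then the same holds with $g_1=P_1$ and with $j$ bounded in terms of $N$ and $\deg P_1$.
\end{prop}
\begin{proof}
Take $\Sigma=\{x\}$. Applying Proposition \ref{prop:ladder} $n$ times, we find that $F_0(\tilde P_1,\ldots,\tilde P_n)$ has bounded cost. By Lemma \ref{lem:effective}, the reductions of $L_j$ contain a transcendence basis $\tilde g$ of $F/F_0$ for a bounded $j$. In the second case we can take $g_1=P_1$. To achieve $dg\neq0$, replace $g_i$ by $g_i+\lambda T_i$ for a general $\lambda\in K$ of large value, leaving $g_1$ unchanged in the second case.
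\end{proof}

\section{The minimum of the weight function}\label{sec:min}
\subsection{Existence of a minimizing divisor}

\begin{theorem}\label{thm:main}
There is an integer $N=N(p,D)>0$ with the following property. Let $(U,\omega)$ be a pair of size $D$ over $K$ with $\wt_{\min}(\omega)>-\infty$. Then $\wt_{\min}(\omega)$ lies in $\frac1N\Z$ and is attained at an $N$-adapted divisorial point. Moreover, it equals $\mu_{g,h}(w)$ for some test pair $(g,h)$ of degree $N$ and some $w\in\Q^n$.
\end{theorem}
\begin{proof}
We argue by induction on $n$, for all $K$ at once. If $n=0$, there is a single point, with ramification index at most $D$; we put $L_j=\cO(U)$, and the last assertion follows from the formula for the trace given after (W3). Let $n\geq1$, and let $N_0$ be the constant in dimension $n-1$.

For a divisorial point $y$ of the $T_1$-line, let $\varphi(y)$ be the infimum of $\wt_\omega$ over $y$. The components of the fiber are pairs of size $D$ over $\mathscr{H}(y)$. By (W2) and the induction hypothesis,
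\begin{equation}\label{eq:integral}
\varphi(y)\in\tfrac1{N_0}v_y(K(T_1)^\times),
\end{equation}
and $\varphi(y)$ is attained at a point $x(y)$ that is $N_0$-adapted in the fiber. Approximate the coefficients of the polynomials $P_2,\ldots,P_n$ by elements of $K(T_1)$ and clear denominators. Then $x(y)$ satisfies $(*)_i$ for $i\geq2$, for any $P_1\in K[T_1]$ whose reduction at $y$ is transcendental.

\smallskip
{\em Step 1: $\varphi$ is piecewise affine along rays.} Let $P\in K[T_1]$ be irreducible and separable. There is a unique point $y_P(\alpha)$ of the Berkovich line over the Gauss point $\eta_\alpha$ of $K(P)$. It comes from a closed disc around a root of $P$, whose logarithmic radius is a decreasing piecewise affine function of $\alpha$. These points form the ray from $\infty$ to the zero of $P$, and every divisorial point lies on such a ray. We claim that $\varphi_P(\alpha)=\varphi(y_P(\alpha))$, defined for $\alpha\in\Q$, is continuous and piecewise affine with rational coefficients, with finitely many pieces on each bounded interval.

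By Propositions \ref{prop:adapted} and \ref{prop:chart}, for each $\alpha$ there are a test pair $(g,h)$ and a vector $w$ with
$$g_1=P,\qquad w_1=\alpha,\qquad\mu_{g,h}(w)\leq\varphi_P(\alpha).$$
The degree of the pair is bounded independently of $\alpha$. So we can use one decomposition into polytopes in Lemma \ref{lem:test} for all $\alpha$; say that its vertices lie in $\frac1{N_2}\Z^n$.

Let $J$ be the closed interval between two consecutive points of $\frac1{N_2}\Z$, and let $\alpha$ lie in its interior. A polytope containing $w$ projects onto an interval containing $J$. Minimizing $\mu_{g,h}$ on the fibers of this projection gives an affine function $\lambda_\alpha$ on $J$. By Lemma \ref{lem:test}(1), we have $\varphi_P\leq\lambda_\alpha$ on $J\cap\Q$, with equality at $\alpha$. The slopes of the $\lambda_\alpha$ lie in a finite set. Their constant terms lie in a discrete group and are bounded below, because $\varphi$ is. Hence, on the interior of $J$, the function $\varphi_P$ is the minimum of finitely many $\lambda_\alpha$.

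At an endpoint of $J$, it is at most this minimum. Lemma \ref{lem:slope}, applied to valuations with $\nu(\tilde P)$ of either sign, gives $\varphi_P(\alpha\pm\varepsilon)\leq\varphi_P(\alpha)+O(\varepsilon)$ at every $\alpha$. So equality holds at the endpoints as well.

\smallskip
{\em Step 2: the slopes have bounded denominators.} Let $y$ be a divisorial point. Choose a center $a$ of minimal degree over $K$ for a disc that defines $y$, and let $P$ be its minimal polynomial. After a small perturbation, $P$ is separable. Write $y=y_P(\alpha_0)$. We claim that the slope of $\varphi_P$ to the left of $\alpha_0$ lies in $\frac1{N_0}\Z$.

The values $v(a-b)$, for $b$ of smaller degree than $a$, lie in a discrete group. So for $\alpha$ slightly less than $\alpha_0$, the disc of $y_P(\alpha)$ still contains no such $b$. A non-zero polynomial $Q$ with $\deg Q<\deg P$ therefore has value $v(Q(a))$ at $y_P(\alpha)$, and its reduction is algebraic. The reduction of $P$ is transcendental. Expanding polynomials in powers of $P$, we see that the value group of $y_P(\alpha)$ lies in $\Gamma+\alpha\Z$, where $\Gamma=v(K(a)^\times)$. By \eqref{eq:integral}, $N_0\varphi_P(\alpha)\in\Gamma+\alpha\Z$. Taking $\alpha$ with denominator a high power of any given prime, we find that this prime does not divide the denominator of the slope of $N_0\varphi_P$.

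\smallskip
{\em Step 3: descending edges contain adapted points.} Suppose that $\varphi_P$ has constant slope $-\gamma$ on an open interval, with $\gamma\geq1/N_0$. We claim that $x=x(y_P(\alpha))$ satisfies $(*)_1$ with $P_1=P$, for all $\alpha$ in the interval with sufficiently large denominator. In this step, bounds may depend on $P$, but not on $\alpha$.

By Propositions \ref{prop:adapted} and \ref{prop:chart}(1), there is a bounded number of functions $z_1,\ldots,z_M\in L_j$, with $j$ bounded, whose reductions generate $F$ over $F_0$. We can assume that $z_1=P$, that $\tilde z_1,\ldots,\tilde z_n$ are algebraically independent, and that $f$ is on the list. Choose $t_1,\ldots,t_d$ among the $\tilde z_i$, $\tilde\pi$ and the elements of $k$ such that $dt\neq0$. By \eqref{eq:L}, the quotient $dt/\widetilde{dT}$ lies in $V_{j'}$ with $j'$ bounded. Up to $F_0^\times$ it is homogeneous in $\mathrm{gr}_xE$, so up to $F_0^\times$ it is the reduction of an element of $L_{j'}$. We add this element to the list.

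For $i>n$, the functions $z_1,\ldots,z_n,z_i$ satisfy a relation of bounded degree. Its terms of least value give a non-trivial relation $\chi_i$ between the reductions. If $a$ is the difference of two exponents in $\chi_i$, then $a$ is bounded and $a\cdot v_x(z)\in\Z$. If these vectors $a$ had $(1,0,\ldots,0)$ in their $\Q$-span, then $\alpha$ would have bounded denominator. So for our $\alpha$ there is $\delta\in\Z^M$ with $\delta_1\neq0$ that is orthogonal to all of them.

The $\chi_i$ are homogeneous for the grading of $F_0[Z_1,\ldots,Z_M]$ with weights $\delta$. The kernel of the map $Z_i\mapsto\tilde z_i$ is a minimal prime over $(\chi_i)_{i>n}$, so it is homogeneous too. Thus $F_0[\tilde z]$ acquires a new grading, in which $F_0$ has degree zero and $\tilde P$ has non-zero degree. By the choice of the list, $\tilde\omega$ is homogeneous for it. Write $F=F^\circ(u)$, where $F^\circ$ is the field of fractions of degree zero and $u$ is homogeneous of minimal positive degree. For a sufficiently divisible $r$ we then have
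$$s:=\tilde P^{r\gamma}\,\tilde\omega^{r/m}=u^i\,s^\circ\,(\dlog u)^r,\qquad i\in\Z,\quad s^\circ\in\omega_{F^\circ}^{\otimes r}.$$

Suppose that $\nu$ is trivial on $F_0$, and that either $\nu(\tilde P)\neq0$ or $\nu$ is trivial on $F_0(\tilde P)$. Lemma \ref{lem:slope} gives
$$\varphi_P(\alpha)-\varepsilon\gamma\nu(\tilde P)\leq\wt_\omega(x_\varepsilon)\leq\varphi_P(\alpha)+\varepsilon A_{\tilde\omega}(\nu),$$
that is, $A_s(\nu)\geq0$. Taking for $\nu$ the orders at $u=0$ and $u=\infty$, we get $i=0$.

Next, a divisorial valuation $\nu^\circ$ of $F^\circ/F_0$ has a Gauss extension $\nu$ to $F^\circ(u)$ with $\nu(\tilde P)=0$. This extension is trivial on $F_0(\tilde P)$, so $A_{s^\circ}(\nu^\circ)=A_s(\nu)\geq0$. Hence $s^\circ$ is bounded over $F_0$. The product of a logarithmic form on $F^\circ$ with $\dlog u$ is logarithmic, so $s$ is bounded over $F_0$ as well. This is $(*)_1$.

\smallskip
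{\em Step 4: conclusion.} Let $y$ be any divisorial point of the line. Follow the path from $y$ towards $\infty$ until it meets the ray of $T_1$, at a point $y^0$. By Step 1, $\varphi$ has a minimum on this segment. Let $y^*$ be the minimizing point nearest to $y^0$.

If $y^*=y^0$, then $x(y^*)$ is $N_0$-adapted with $P_1=T_1$. Otherwise, choose $P$ for $y^*$ as in Step 2. The slope of $\varphi_P$ to the left of $y^*$ is negative, hence equal to $-\gamma$ with $\gamma\geq1/N_0$. Step 3 then gives $N_0$-adapted points with weight arbitrarily close to $\varphi(y^*)\leq\varphi(y)$. In either case, we conclude that $\wt_{\min}(\omega)$ is the infimum of the weights of the $N_0$-adapted points.

For such a point $x$, Propositions \ref{prop:adapted} and \ref{prop:chart} give a test pair $(g,h)$ with $\mu_{g,h}(w)\leq\wt_\omega(x)$ for some $w$. Its degree is now bounded in terms of $p$ and $D$ alone. By Lemma \ref{lem:test}(2), we can move $w$ to a vertex without increasing $\mu_{g,h}$. Then $\mu_{g,h}(w)\in\frac1N\Z$ for a bounded $N$, and there is a divisorial point $\xi$ with
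$$\wt_{\min}(\omega)\leq\wt_\omega(\xi)\leq\mu_{g,h}(w)\leq\wt_\omega(x).$$
Since $\frac1N\Z$ is discrete, the first two inequalities are equalities once $\wt_\omega(x)$ is close enough to $\wt_{\min}(\omega)$. So the infimum lies in $\frac1N\Z$ and is attained.

Finally, repeat the construction of $y^*$, starting from the image $y$ of a minimizing point. Then $x(y^*)$ is a minimizing point, and we check that it is $N_0$-adapted. We may assume that $y^*\neq y^0$. By Lemma \ref{lem:slope}, we have $A_{\tilde\omega}(\nu)\geq0$ for all divisorial $\nu$ that are trivial on $F_0$, and $A_{\tilde\omega}(\nu)\geq-\gamma\nu(\tilde P)$ when $\nu(\tilde P)<0$. Together these give $(*)_1$.
\end{proof}

\begin{corollary}\label{cor:nonempty}
Let $X$ be a smooth and proper $K$-variety and let $\omega$ be a non-zero regular pluricanonical form on $X$. Then $\wt_{\min}(\omega)$ is rational and $\Sk(X,\omega)$ is non-empty. In particular, $\Sk(X)$ is non-empty if and only if $X$ has non-negative Kodaira dimension.
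\end{corollary}
\begin{proof}
We only need a lower bound for the weight. Let $\cX$ be any proper flat $R$-model of $X$. For some $i$, the form $\pi^i\omega$ comes from a section of $(\Omega^n_{\cX/R})^{\otimes m}$. Every divisorial point has a center on $\cX$, so $\wt_\omega\geq-i/m$ by (W1).
\end{proof}

\subsection{Base change}
\sss For a finite extension $K_1$ of $K$, we compute weights on $X_{K_1}$ with the valuation that extends $v$. Wild ramification can change the minimal weight. The uniformity in Theorem \ref{thm:main} implies that this eventually stops.

\begin{theorem}\label{thm:stable}
Let $X$ be a smooth, proper, geometrically connected $K$-variety and let $\omega$ be a non-zero regular pluricanonical form on $X$. There is a finite extension $K_1/K$ such that
$$\wt_{\min}(\omega_{K_2})=\wt_{\min}(\omega_{K_1})$$
for all finite extensions $K_2/K_1$, and such that this value is attained at a component of the special fiber of a smooth (not necessarily proper) model of $X_{K_1}$.
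\end{theorem}
\begin{proof}
Restrict to a pair $(U,\omega)$ of size $D$. Its size is unchanged by base change, and so are the functions $\mu_{g,h}$. Let $\mathcal S\subset\Q$ be the set of all values $\mu_{g,h}(w)$, for test pairs of degree $N(p,D)$ over an algebraic closure $K^a$. By Theorem \ref{thm:main}, $\mathcal S$ contains $\wt_{\min}(\omega_{K_2})$ for every finite extension $K_2$ of $K$. It is bounded below by Lemma \ref{lem:test}(1), because the lower bound in the proof of Corollary \ref{cor:nonempty} survives base change.

We claim that $\mathcal S$ has a least element. The test pairs form a constructible subset of a finite-dimensional vector space over $K^a$. By Noetherian induction, we can divide it into finitely many subvarieties on which the characteristic polynomials in the proof of Lemma \ref{lem:test} are given by fixed rational expressions in $g$. We can assume that the coefficients $c_1,\ldots,c_r$ of these expressions are invertible regular functions on the subvariety. Then $\mu_{g,h}(w)$ is a continuous rational piecewise affine function of $w$ and the values $v(c_i)$. By the fundamental theorem of tropical geometry, including the Zariski density of the fibers of tropicalization \cite[\S\S3.2--3.3]{MaSt}, the vectors $(v(c_i))$ are exactly the rational points of a finite union of closed rational polyhedra. A function of this kind that is bounded below attains its infimum at a rational point. This proves the claim.

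Choose $(g,h)$ and $w$ that realize $\min\mathcal S$, and a finite extension $K_1$ over which $(g,h)$ is defined. For every finite $K_2/K_1$, Lemma \ref{lem:test}(1) shows that $\wt_{\min}(\omega_{K_2})=\min\mathcal S$ and that this value is attained over $\eta_w$. By elimination of ramification \cite{Epp,St}, we can enlarge $K_1$ so that the valuation rings of the finitely many points over $\eta_w$ are essentially smooth over the valuation ring of $K_1$.
\end{proof}

\subsection{The log canonical threshold of the special fiber}

\begin{corollary}\label{cor:lct}
Let $\cX$ be a connected regular flat projective $R$-scheme with smooth generic fiber. The log canonical threshold of $\cX_k$ in $\cX$, defined as an infimum over all divisors over $\cX$, is rational and is attained by a divisor.
\end{corollary}
\begin{proof}
The threshold equals $1+\inf_x\psi(x)$, where $\psi(x)\geq-1$ is the weight at $x$ of a local generator of $\omega_{\cX/R}$. Write $\omega_{\cX/R}=\mathcal A\otimes\mathcal B^{-1}$, where $\mathcal A$ and $\mathcal B$ are generated by non-zero global sections $a_i$ and $b_j$. Put $\theta_i=a_i/b_0$ and $\beta_j=b_j/b_0$. Then $\psi$ is the minimum of the functions
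$$\psi_i(x)=\wt_{\theta_i}(x)-\min_jv_x(\beta_j).$$

Let $K_1$ be the completion of $K(u_0,\ldots,u_r)$ at the Gauss point $\eta_0$, and put $\beta=\sum u_j\beta_j$. Let $x_1$ be a divisorial point over $K_1$ with image $x$, and choose $j$ with $v_x(\beta_j)$ minimal. Over the function field of $\cX$, replacing $u_j$ by $\beta$ in $\dlog u$ gives the form $(u_j\beta_j/\beta)\dlog u$. So (W1) and (W2) yield $\wt_{\theta_i/\beta}(x_1)\geq\psi_i(x)$, with equality for the Gauss extension of $x$. By Theorem \ref{thm:main}, applied to $\theta_i/\beta$, each $\psi_i$ attains its infimum.
\end{proof}

\end{document}
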